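\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sb}{\mathbb S}
\newcommand{\prob}{\mathbb P}
\newcommand{\esp}{\mathbb E}
\newcommand{\G}{\mathbf G}
\newcommand{\Abf}{\mathbf A}
\newcommand{\di}{\mathrm d}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Rc}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\mathfrak}
\newenvironment{miniabstract}{\begin{center}\begin{minipage}{0.8\linewidth}\small}{\end{minipage}\end{center}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

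\title{Power decay in the renewal theorem in $\mathbb R^{\lowercase{d}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be a strongly irreducible and proximal probability measure on $\SL_d(\R)$ with an exponential moment, and let $G$ be the Green operator of the linear random walk on $\R^d$. Boyer showed that, for H\"older $f$, the error in the renewal theorem for $Gf(x)$ decays like a negative power of $|\ln\|x\||$ as $x\to0$. Li obtained a power of $\|x\|$ when the Zariski closure of the walk is connected and split.

We obtain a power of $\|x\|$ with no condition on the Zariski closure. We also remove proximality, provided the walk has a spectral gap on the compact quotient of this closure. That condition is empty when there is no compact factor. It cannot be omitted in general, and the exponential moment is necessary.

The main step is a uniform spectral gap for Zariski dense random walks in the unitary principal series of an arbitrary real semisimple algebraic group, on spaces of H\"older sections.
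\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $d\geq2$, let $\rho$ be a Borel probability measure on $\SL_d(\R)$ and let $\Gamma_\rho$ be the group generated by its support. Write $S_n=g_n\cdots g_1$, where the $g_i$ are independent with law $\rho$. The measure is \emph{strongly irreducible} if $\Gamma_\rho$ preserves no finite union of proper nonzero subspaces. It is \emph{proximal} if some element of $\Gamma_\rho$ has a simple, strictly dominant eigenvalue. It has an \emph{exponential moment} if $\int\|g\|^\eps\di\rho<\infty$ for some $\eps>0$. By Furstenberg's theorem, the Lyapunov exponent $\lambda=\lim\frac1n\esp\ln\|S_n\|$ is positive when $\rho$ is strongly irreducible, $\Gamma_\rho$ is unbounded and $\int\ln\|g\|\di\rho<\infty$.

Following \cite{Boy16}, we let the walk act also on a finite set $\Abf$, through a Borel action of $\Gamma_\rho$. For a function $f$ on $\R^d\times\Abf$, put
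\[
Pf(x,a)=\int f(gx,ga)\,\di\rho(g),\qquad Gf=\sum_{n\geq0}P^nf .
\]
The renewal theorem of Kesten \cite{Kes74} and Guivarc'h--Le Page \cite{GL16} describes $Gf$ near $x=0$. Fix a Euclidean norm, and let $\nu_{x,a}$ be the Ces\`aro limit of the laws of $(S_nx/\|S_nx\|,S_na)$ on $\Sb^{d-1}\times\Abf$. For such limits see \cite{BQ14}; their existence in our setting is part of Lemma~\ref{l:smooth}. The main term and the remainder are
\[
\Pi_0f(x,a)=\int\!\!\int_{\|x\|}^{\infty}f(ry,b)\,\frac{\di r}r\,\di\nu_{x,a}(y,b),\qquad \Rc=G-\frac1\lambda\Pi_0 .
\]
This is the operator $\Pi_0$ of \cite[Theorem 4.1]{Boy16}. We use it rather than the product formula \cite[(1.4)]{Boy16}, because the sign of $S_nx$ may be correlated with $S_na$.

For $0<\gamma\leq1$, let $\mathcal C^\gamma_\omega$ be the space of functions on $\R^d\times\Abf$ that tend to $0$ at infinity and satisfy
\[
\|f\|_{\gamma,\omega}=\sup_{x\neq y,\ a}\frac{|f(x,a)-f(y,a)|}{\omega(x,y)^\gamma}<\infty,\qquad
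\omega(x,y)=\frac{\|x-y\|}{(1+\|x\|)(1+\|y\|)} .
\]

For strongly irreducible and proximal measures with an exponential moment, Boyer \cite{Boy16} proved that $\Rc f$ converges at the origin with an error $O(|\ln\|x\||^{-\alpha})$. Li \cite[Theorem 1.1]{Li22} replaced this by a power of $\|x\|$, for smooth radial $f$, when the Zariski closure of $\Gamma_\rho$ is a Zariski connected semisimple group \emph{split over $\R$}. Li and Sahlsten \cite{LS20} treated functions depending on the direction, again for split groups. These proofs rest on Fourier decay of the stationary measure and on the discretized sum-product theorem. They leave out, for instance, $\mathrm{SO}(n,1)$ for $n\geq3$ and $\SL_n(\C)$.

Our first result gives a power rate under Boyer's hypotheses alone.

\begin{theorem}\label{t:prox}
Let $\rho$ be strongly irreducible and proximal, with an exponential moment. Assume that the walk on $\Abf$ is irreducible and aperiodic. There is $\kappa>0$ such that for every $\gamma\in(0,1]$ there is $C$ with the following property.

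Let $f\in\mathcal C^\gamma_\omega$ satisfy $\sum_af(0,a)=0$, and extend $\Rc f$ by $\Rc f(0,a)=\sum_nP^nf(0,a)$. Then $\Rc f\in\mathcal C^{\kappa\gamma}_\omega$ and $\|\Rc f\|_{\kappa\gamma,\omega}\leq C\|f\|_{\gamma,\omega}$. In particular,
\[
\Bigl|\Bigl(G-\frac1\lambda\Pi_0\Bigr)f(x,a)-\sum_{n\geq0}P^nf(0,a)\Bigr|\leq C\|x\|^{\kappa\gamma}\|f\|_{\gamma,\omega}.
\]
\end{theorem}

One would like to drop proximality as well. Suppose that $\rho$ is strongly irreducible. The Zariski closure $\G$ of $\Gamma_\rho$ is then reductive, and its identity component has compact centre. Let $\G_\nc$ be the connected subgroup generated by its noncompact simple factors. The quotient $Q=\G/\G_\nc$ is a compact Lie group. Consider the condition
\begin{itemize}
\item[(SG)] There is $c>0$ such that $\|\varphi-\int\varphi(g\,\cdot)\,\di\rho(g)\|_2\geq c\|\varphi\|_2$ for every $\varphi\in\mathrm L^2(Q)$ with zero mean on each connected component of $Q$.
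\end{itemize}
It holds trivially when $\G$ has no compact factor of positive dimension, as for $\SL_n(\C)$ acting on $\C^n$. For spectral gaps in compact simple groups, see \cite{BS16}.

\begin{theorem}\label{t:general}
Let $\rho$ be strongly irreducible, with an exponential moment. Assume that $\Gamma_\rho$ is unbounded and that \textup{(SG)} holds. Let $\Abf$ be any finite $\Gamma_\rho$-set. There is $\kappa>0$ such that for every $\gamma\in(0,1]$ there is $C$ with the following property. If $f\in\mathcal C^\gamma_\omega$ vanishes on $\{0\}\times\Abf$, then $\Rc f$, extended by $0$ there, belongs to $\mathcal C^{\kappa\gamma}_\omega$ and
\[
\|\Rc f\|_{\kappa\gamma,\omega}\leq C\|f\|_{\gamma,\omega}.
\]
\end{theorem}

The next proposition, in which $\Abf$ is a point, shows the limits of such a statement.

\begin{proposition}\label{p:sharp}\leavevmode
\begin{enumerate}
\item Let $\rho$ be strongly irreducible, with $\Gamma_\rho$ unbounded and $\int\ln\|g\|\di\rho<\infty$. Suppose that $|\Rc f(x)|\leq C\min(\|x\|,\|x\|^{-1})^\beta$ for some $\beta>0$ and some nonzero radial continuous $f\geq0$ with compact support in $\R^d\setminus\{0\}$. Then $\rho$ has an exponential moment.
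\item There is a finitely supported, strongly irreducible $\rho$ on $\SL_4(\R)$, with $\Gamma_\rho$ unbounded, such that for every $\beta>0$ the bound $\Rc f(x)=O(\|x\|^\beta)$ fails for some $f\in\mathcal C_c^\infty(\R^4\setminus\{0\})$.
\item For no measure $\rho$ can the exponent $\kappa\gamma$ in Theorem~\ref{t:general} be replaced by one larger than $\gamma$.
\end{enumerate}
\end{proposition}

Thus, under (SG), the conclusion of Theorem~\ref{t:general} is equivalent to the exponential moment, and (SG) cannot be omitted. We do not claim that (SG) is necessary for each individual measure, and we do not determine the best $\kappa$.

As in \cite{Boy16}, the rate comes from the operators
\[
P(it)f(x,a)=\int\|gx\|^{-it}f\bigl(gx/\|gx\|,ga\bigr)\,\di\rho(g)
\]
on $\Sb^{d-1}\times\Abf$. Boyer bounds their resolvents at $1$ polynomially in $t$. We show that their spectral radii stay away from $1$.

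\begin{theorem}\label{t:sphere}
Under the hypotheses of Theorem~\ref{t:prox}, for every small $\gamma>0$ and every $t_0>0$ there are $C,c>0$ such that
\[
\|P(it)^n\|_{\mathcal C^{0,\gamma}(\Sb^{d-1}\times\Abf)}\leq C(1+|t|)^Ce^{-cn}\qquad(|t|\geq t_0,\ n\geq0).
\]
\end{theorem}

This follows from Theorem~\ref{t:gap}, which extends \cite[Theorem 1.4]{Li22} to groups that need not be split or connected, and to all unitary principal series.

Its proof has two parts. In Section~\ref{s:chains} we run the majorant argument of Dolgopyat \cite{Dol98,Dol02} on a uniformly contracting product of independent factors. Measuring scales by words rather than by balls goes back to Stoyanov \cite{Sto11}. Related estimates for uniformly hyperbolic systems appear in \cite{Nau05}, in \cite{OW16} (uniformity in a unitary twist), in \cite{CS22} (holonomy in rank one) and in \cite{CS24,DMS24} (Anosov groups).

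In Section~\ref{s:walk} we show that, after conditioning, the random walk is such a product with high probability. This is a variant of the pivoting of Gou\"ezel \cite{Gou22}, adapted to matrices by P\'eneau \cite{Pen24}. Conditioning before applying Dolgopyat's method was used for self-conformal measures by Algom, Rodriguez Hertz and Wang \cite{ARW23}.

Section~\ref{s:renewal} deduces Theorem~\ref{t:general}. There we handle the lack of proximality through a compact extension of the flag variety, as in \cite{BQ14} and in the local limit theorem of Grama, Quint and Xiao \cite{GQX26}. Proposition~\ref{p:sharp} is proved in the appendix.

\subsection{Proofs}

\begin{miniabstract}
We deduce the two statements on proximal measures from Theorems~\ref{t:general} and~\ref{t:gap}, using the notation of \S\ref{ss:bruhat} and \S\ref{ss:renprel}.
\end{miniabstract}

\begin{proof}[Proof of Theorem~\ref{t:prox}]
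By proximality, the highest weight space $V^+$ is a line. The connected compact normal subgroup $\mathbf C$ fixes it pointwise, hence is trivial by irreducibility. So $Q$ is finite and (SG) holds.

Let $q=\sum_nP^nf(0,\cdot)$, so that $q-Pq=f(0,\cdot)$ and $\sum_aq(a)=0$. Put $h(x,a)=q(a)\psi(\|x\|)$, where $\psi$ is smooth, compactly supported and equal to $1$ near $0$. We have $\omega(gx,gy)\leq\|g\|\|g^{-1}\|^2\omega(x,y)$. Hence, for a fixed small $\eta>0$, the function $f_1=f-h+Ph$ satisfies $\|f_1\|_{\eta\gamma,\omega}\leq C\|f\|_{\gamma,\omega}$. It vanishes on $\{0\}\times\Abf$.

The walk on $\prob(\R^d)\times\Abf$ has a unique stationary measure \cite[Proposition 2.5]{Boy16}. It is the product of the stationary measure on $\prob(\R^d)$ and the uniform measure, and each $\nu_{x,a}$ projects onto it. The functions $h$ and $Ph$ are even in $x$ and have zero sum over $a$, so $\Pi_0h=\Pi_0Ph=0$. Moreover $G(h-Ph)=h$ for $x\neq0$. Thus $\Rc f=\Rc f_1+h$, and Theorem~\ref{t:general} applies to $f_1$.
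\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sphere}]
Changing the Euclidean norm costs a power of $1+|t|$, so we use the norm of \S\ref{ss:bruhat}. Let $v$ be a unit vector of $V^+$ and let $\|f\|_\gamma\leq1$. Theorem~\ref{t:gap}, applied to the even and odd parts of $f$ composed with $k\mapsto kv$, gives $|P(it)^nf|\leq C(1+|t|)^2e^{-cn}$ on $\pm Kv\times\Abf$. By \cite[Proposition 2.18]{Boy16},
\[
m_\gamma(P(it)^n\varphi)\leq C\bigl(e^{-cn}m_\gamma(\varphi)+(1+|t|)\|\varphi\|_\infty\bigr).
\]
By (F2) below, the distance from $S_nx/\|S_nx\|$ to $\pm Kv$ has $\gamma$-th moment at most $Ce^{-cn}$. Hence $\|P(it)^{2n}f\|_\infty\leq C(1+|t|)^2e^{-cn}$. Apply the displayed inequality to $\varphi=P(it)^{2n}f$ to conclude.
\end{proof}

\subsection{Notations and conventions}

The positive constants $C,c$ may change from line to line. We write $m_\gamma$ for a H\"older seminorm and $\|f\|_\gamma=\|f\|_\infty+m_\gamma(f)$. An event depending on $n$ holds \emph{with high probability} if it fails with probability at most $Ce^{-cn}$.

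We use the following classical facts, due mainly to Furstenberg, Guivarc'h, Raugi and Le Page; see \cite{BL85,BQ16}. They concern a strongly irreducible measure on $\mathrm{GL}(V)$ for which $\|g\|$ and $\|g^{-1}\|$ have a finite moment of some positive order. In (F2) and (F3) the measure is also proximal.
\begin{itemize}
\item[(F1)] For every $\eps>0$, both $\ln\|S_n\|$ and $\ln\|S_nx\|$ are within $\eps n$ of $n\lambda$ with high probability, with constants independent of the unit vector $x$. If $\lambda>0$, there is $\eta>0$ such that $\esp\|S_nx\|^{-s}\leq Ce^{-csn}$ for $0\leq s\leq\eta$.
\item[(F2)] For small $\gamma>0$ and $\xi,\xi'\in\prob(V)$, one has $\esp\,d(S_n\xi,S_n\xi')^\gamma\leq Ce^{-cn}d(\xi,\xi')^\gamma$. The unique stationary measure on $\prob(V)$ gives no mass to hyperplanes.
\item[(F3)] There is $c_0>0$ such that $\|\wedge^2S_n\|\leq e^{-c_0n}\|S_n\|^2$ with high probability.
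\end{itemize}

\section{Unitary perturbations along contracting chains}\label{s:chains}

\begin{miniabstract}
We study products of independent factors, each uniform on a finite set, separated by strong contractions. Proposition~\ref{p:dolg} shows that the associated unitary cocycle has exponentially small mean.
\end{miniabstract}

\subsection{Preliminaries}

\subsubsection{Bruhat coordinates}\label{ss:bruhat}
In Sections~\ref{s:chains} and~\ref{s:walk}, $\G\subset\SL_d(\R)$ is any noncompact reductive real algebraic group whose identity component $\G^\circ$, for the usual topology, has compact centre. For the structure theory see \cite{Kna02}.

By \cite{Mos55} we may choose the Euclidean norm so that $\G$ is stable under transposition. Put $K=\G\cap\mathrm O(d)$ and give the Lie algebra $\fr g$ the Hilbert--Schmidt norm. Fix a maximal abelian space $\fr a$ of symmetric elements of $\fr g$ and a Weyl chamber. Let $\Delta$ be the set of simple restricted roots, $\fr g_\alpha$ the root spaces, and $\fr n,\bar{\fr n}$ the sums of the positive and negative ones. The corresponding groups are $A,N,\bar N$.

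Let $M$ be the stabilizer of the chamber in $K$ and let $L=MA$, with Lie algebra $\fr l$. Then $M$ meets every component of $\G$, and $L_0=L\cap\G^\circ$ centralizes $A$. Write $\fr g=\fr g_\nc\oplus\fr c$, where $\fr g_\nc$ is the sum of the noncompact simple ideals and $\fr c$ is its centralizer. The connected group $\mathbf C$ with Lie algebra $\fr c$ is compact, normal in $\G$ and contained in $M$. With $K_\nc=K\cap\G_\nc$, we have $\G_\nc=K_\nc AN$ and $K=K_\nc M$.

On the open set $\Omega=\bar NLN$ we write $g=\bar u(g)\ell(g)u(g)$. These coordinates are analytic. For $u$ in $N$ or $\bar N$, set $|u|=|\log u|$. Let $X(g)$ and $Y(g)$ be the projections of $\log u(g)$ and $\log\bar u(g)$ onto
\[
\fr n_1=\bigoplus_{\alpha\in\Delta}\fr g_\alpha\qquad\text{and}\qquad\bar{\fr n}_1=\bigoplus_{\alpha\in\Delta}\fr g_{-\alpha}.
\]
For $l\in L$, let $\theta(l)$ be the norm of $\Ad l$ on $\bar{\fr n}$. For $l=me^H\in L_0$ and $\alpha\in\Delta$, put $z_\alpha(l)=e^{-\alpha(H)}$. The $z_\alpha$ are characters of $L_0$. We have $\max_\alpha z_\alpha(l)\leq\theta(l)$, with equality when the left side is at most $1$.

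\subsubsection{The size of the holonomy}
Let $\pi$ be an irreducible unitary representation of $L$; it has finite dimension. We let it act on $\mathcal H=\mathcal H_\pi\otimes\mathcal K$, where $\mathcal K$ is any finite-dimensional Hilbert space. Define
\[
|\pi|=\max\{\|\di\pi(Z)\|:\ Z\in\fr l\cap\fr g_\nc,\ |Z|\leq1\}.
\]

Put $\fr l_\alpha=[\fr g_\alpha,\fr g_{-\alpha}]$ for $\alpha\in\Delta$. For $\Theta\subset\Delta$, let $\fr l_\Theta=\sum_{\alpha\in\Theta}\fr l_\alpha$, and let $\fr n_\Theta,\bar{\fr n}_\Theta$ be the sums of the root spaces of the positive and negative roots in the span of $\Theta$. These two algebras are generated by their simple root spaces. Hence the $\fr g_{\pm\alpha}$, $\alpha\in\Theta$, generate the subalgebra $\fr s_\Theta=\bar{\fr n}_\Theta\oplus\fr l_\Theta\oplus\fr n_\Theta$. In particular $\fr l_\Delta=\fr l\cap\fr g_\nc$.

Consider the Casimir operators $-\sum_Z\di\pi(Z)^2$, where $Z$ runs over an orthonormal basis of $\fr l_\alpha$. They commute with $\pi(L_0)$ and with each other. Since $M$ permutes them, their sum is scalar. \emph{In the rest of this section we work in one of their joint eigenspaces} and denote the eigenvalues by $p_\alpha^2$. As $\sum p_\alpha^2$ is the same on every eigenspace,
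\begin{equation}\label{e:palpha}
c|\pi|\leq\max_\alpha p_\alpha\leq C|\pi| .
\end{equation}
For $l\in L_0$, $X\in\fr n_1$ and $Y\in\bar{\fr n}_1$, set
\[
s(l)=\max_{\alpha\in\Delta}p_\alpha z_\alpha(l),\qquad B_l(X,Y)=\sum_{\alpha\in\Delta}\di\pi\bigl([X_\alpha,\Ad(l)Y_{-\alpha}]\bigr).
\]

\begin{lemma}\label{l:hol}
The following hold with constants independent of $\pi$ and $\mathcal K$.
\begin{enumerate}
\item For every unit vector $v$, one has $c\,s(l)\leq\max_{|X|,|Y|\leq1}|B_l(X,Y)v|\leq Cs(l)$.
\item Let $R\geq1$, $u\in N$ and $\bar u\in\bar N$, with $|u|,|\bar u|\leq R$. If $l\in L_0$ and $\theta(l)$ is small in terms of $R$, then $ul\bar ul^{-1}\in\Omega$ and $\pi(\ell(ul\bar ul^{-1}))=e^S$, where $S$ is skew-adjoint and
\[
\|S-B_l(X(u),Y(\bar u))\|\leq C_R\,\theta(l)s(l).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\sum_Z|\di\pi(Z)v|^2=p_\alpha^2$ for an orthonormal basis of $\fr l_\alpha$. This gives the upper bound. It also gives a basis vector with $|\di\pi(Z)v|\geq cp_\alpha$. This vector is a bounded combination of brackets of unit vectors of $\fr g_\alpha$ and $\fr g_{-\alpha}$. On $\fr g_{-\alpha}$, the map $\Ad l$ is $z_\alpha(l)$ times an isometry. The lower bound follows.

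(2) We first check that $\log\ell(uy)\in\fr l_\Theta$ when $y\in\exp\bar{\fr n}_\Theta$ is small. Write $u=u_1u_2$, with $u_1\in\exp\fr n_\Theta$ and $u_2$ in the unipotent radical of the parabolic subgroup attached to $\Theta$. Since $y$ normalizes this radical, $\ell(uy)=\ell(u_1y)$. For small $u_1$ the claim holds because $\fr s_\Theta$ is a subalgebra. It extends to $|u_1|\leq R$ by analyticity.

For $z\in\R^\Delta$, let $D_z$ act on $\fr g_{-\beta}$, $\beta=\sum n_\alpha\alpha$, by $\prod z_\alpha^{n_\alpha}$. Write $l=me^H$ and $Y'=\Ad(m)\log\bar u$. Then $l\bar ul^{-1}=\exp(D_zY')$ for $z=(z_\alpha(l))$. For $z$ near $0$, put
\[
E(z)=\log\ell\bigl(u\exp(D_zY')\bigr)-\sum_\alpha z_\alpha[X(u)_\alpha,Y'_{-\alpha}].
\]
The derivative of the first term at $0$ with respect to $z_\alpha$ is the $\fr l$-component of $\Ad(u)Y'_{-\alpha}$, which is $[X(u)_\alpha,Y'_{-\alpha}]$. So $E(0)=0$ and $|\di E(z)|\leq C_R|z|$. Moreover $E(z)\in\fr l_\Theta$ when $z$ is supported on $\Theta$.

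Number the simple roots so that $z_1\geq z_2\geq\cdots$, and write $E(z)=\sum_iE_i$ with
\[
E_i=E(z_1,\dots,z_i,0,\dots,0)-E(z_1,\dots,z_{i-1},0,\dots,0).
\]
Then $E_i\in\fr l_1+\dots+\fr l_i$ and $|E_i|\leq C_Rz_1z_i$. Therefore
\[
\|\di\pi(E_i)\|\leq C_Rz_1z_i\max_{j\leq i}p_j\leq C_Rz_1\max_{j\leq i}z_jp_j\leq C_R\theta(l)s(l).\qedhere
\]
\end{proof}

\subsubsection{Chains}
Fix a finite set $I$ with $q$ elements and a number $R\geq1$.

\begin{definition}
A family $(h(\xi))_{\xi\in I}$ in $\Omega$ is \emph{$R$-admissible} if
\begin{itemize}
\item $|u(h(\xi))|$, $|\bar u(h(\xi))|$ and $\theta(\ell(h(\xi)))$ are at most $R$ for all $\xi$;
\item the convex hulls of $\{X(h(\xi))-X(h(\xi'))\}$ and of $\{Y(h(\xi))-Y(h(\xi'))\}$ contain the balls of radius $1/R$ about $0$ in $\fr n_1$ and $\bar{\fr n}_1$.
\end{itemize}
Let $\delta>0$ and let $D\geq1$ be an integer. An \emph{$(R,\delta,D)$-chain of length $J$} consists of $a_0,\dots,a_J\in A$, $R$-admissible families $h_1,\dots,h_J$ in $\G^\circ$, a point $y\in\bar N$ with $|y|\leq R$, and positive numbers $d_1,\dots,d_J$, such that for all $\alpha,\xi,i,j$,
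\[
e^{-D}\leq z_\alpha(a_i)\leq\delta,\qquad z_\alpha\bigl(a_i\ell(h_j(\xi))\bigr)\geq2e^{-d_j},\qquad\sum_{j:\,d_j>D}d_j\leq\frac J8 .
\]
\end{definition}

Given a chain, let $\xi_1,\dots,\xi_J$ be independent and uniform in $I$, and write $h_j=h_j(\xi_j)$. Let $\varrho_j$ be any unitary operator of $\mathcal K$ depending only on $\xi_j$. Define
\[
x_J=a_Jya_J^{-1},\qquad x_{j-1}=\bar u(a_{j-1}h_jx_j),\qquad U_j=\varrho_j\,\pi\bigl(\ell(a_{j-1}h_jx_j)\bigr)^{-1}.
\]
The unitary operator $U_j$ depends on $\xi_j,\dots,\xi_J$ and preserves our eigenspace. For $0\leq i<j\leq J$, put
\[
w_{i,j}=a_ih_{i+1}a_{i+1}\cdots h_{j-1}a_{j-1},\qquad l_{i,j}=\ell(w_{i,j}),\qquad s_{i,j}=s(l_{i,j}).
\]
These depend only on $\xi_{i+1},\dots,\xi_{j-1}$. The next lemma says that $s_{i,j}$ measures the influence of $\xi_j$ on $U_i$. In the rest of this section, the constants in $O(\cdot)$ depend only on $\G$ and $R$.

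\begin{lemma}\label{l:chain}
If $\delta$ is small in terms of $R$, these objects are well defined and the following hold.
\begin{enumerate}
\item $|x_i|$, $|\bar u(w_{i,j})|$ and $|u(w_{i,j})|$ are at most $2R\delta$.
\item $\theta(l_{i,j})\leq\delta e^{-(j-i-1)}$, \ $s_{i-1,j}\leq2R\delta\,s_{i,j}$ \ and \ $s_{i,j+1}\geq e^{-d_j}s_{i,j}$.
\item $x_i=\bar u(w_{i,j})\,l_{i,j}\,y'\,l_{i,j}^{-1}$, where $y'\in\bar N$ and $\log y'=\log\bar u(h_j)+O(\delta)$.
\item For $i\geq1$ we have $U_i=e^{-S}U_{i,j}$, where $U_{i,j}$ is unitary and depends only on $\xi_i,\dots,\xi_{j-1}$, and $S$ is skew-adjoint with
\[
S=B_{l_{i,j}}\bigl(X(h_i),Y(h_j)\bigr)+O(\delta s_{i,j}).
\]
In particular $\|U_i-U_{i,j}\|\leq C_1s_{i,j}$, with $C_1$ depending only on $\G$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ belong to an admissible family and let $x\in\bar N$ with $|x|\leq2R\delta$. The Bruhat coordinates of $u(h)x$ are within $O(\delta)$ of $(1,1,u(h))$. Since $\theta(\ell(h))\leq R$, we get $hx\in\Omega$ and
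\begin{equation}\label{e:hx}
\begin{gathered}
\log\bar u(hx)=\log\bar u(h)+O(\delta),\qquad\log u(hx)=\log u(h)+O(\delta),\\
\ell(hx)=\ell(h)l'\quad\text{with } l'=1+O(\delta).
\end{gathered}
\end{equation}
Thus $|\bar u(a_ihx)|\leq2R\delta$. Induction and transposition give (1).

By \eqref{e:hx}, $l_{i-1,j}=a_{i-1}\ell(h_i)l'l_{i,j}$ with $\frac12\leq z_\alpha(l')\leq2$. In the same way $l_{i,j+1}=l_{i,j}l''\ell(h_j)a_j$ with $\frac12\leq z_\alpha(l'')\leq2$. This gives (2).

We have $x_i=\bar u(w_{i,j}h_jx_j)$. So (3) holds with $y'=\bar u\bigl(u(w_{i,j})\bar u(h_jx_j)\bigr)$.

Finally, let $h'=h_i\bar u(w_{i,j})$. By (3),
\[
\ell(a_{i-1}h_ix_i)=a_{i-1}\ell(h')\,\ell\bigl(u(h')\,l_{i,j}y'l_{i,j}^{-1}\bigr).
\]
Take $U_{i,j}=\varrho_i\pi(a_{i-1}\ell(h'))^{-1}$. Since $X(h')=X(h_i)+O(\delta)$ and $Y(y')=Y(h_j)+O(\delta)$, Lemma~\ref{l:hol} gives (4).
\end{proof}

\subsection{Cancellation along a chain}

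\subsubsection{Statement of the proposition}

\begin{proposition}\label{p:dolg}
Let $\delta$ be small enough in terms of $R$. For all $D$ and $t_0>0$ there are $C,c>0$ such that, for every $(R,\delta,D)$-chain of length $J$, every $\pi$ with $|\pi|\geq t_0$ and every choice of the $\varrho_j$,
\[
\bigl\|\esp(U_J\cdots U_1\mid\xi_1,\dots,\xi_{J_0})\bigr\|\leq C(1+|\pi|)e^{-cJ},\qquad J_0=\lfloor J/2\rfloor .
\]
\end{proposition}

\subsubsection{Proof of the proposition}
Assume $2R\delta\leq1/4$. Freeze $\xi_1,\dots,\xi_{J_0}$. Let $\esp_i$ denote averaging over $\xi_i$ if $i>J_0$, and evaluation at the frozen value otherwise. Fix a unit vector $F_0$ and put $F_i=\esp_i(U_iF_{i-1})$, a function of $\xi_{i+1},\dots,\xi_J$. We must bound $|F_J|$.

\medskip\noindent\emph{Step 1: good indices.}
By \eqref{e:palpha}, $s_{i,i+1}\geq ce^{-D}t_0$. Fix $\eps\in(0,\delta]$ smaller than this lower bound, and set
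\[
T_i=\min\{j\in(i,J]:\ s_{i,j}\leq\eps\},
\]
with $T_i=\infty$ if there is no such $j$. Then $T_i\geq i+2$. Call $i$ \emph{good} if $i>J_0$, $D$ divides $i$, $T_i<\infty$ and $d_{T_i-1}\leq D$. The event that $i$ is good with $T_i=j$ depends only on $\xi_{i+1},\dots,\xi_{j-1}$. On this event, Lemma~\ref{l:chain}(2) gives
\begin{equation}\label{e:good}
e^{-D}\eps\leq s_{i,j}\leq\eps,\qquad T_{i'}\leq j-1\quad\text{for all }i'\leq i-D,
\end{equation}
whatever the other variables are. Indeed $\eps<s_{i,j-1}\leq e^Ds_{i,j}$ and $s_{i',j-1}\leq e^{-D}s_{i,j-1}$. In particular, distinct good indices have distinct $T_i$.

There are at least $J/(2D)-1$ multiples of $D$ in $(J_0,J]$. Those with $T_i=\infty$ satisfy $J-i\leq\ln(1+|\pi|)+C$. If $T_i=j$, then $e^{-d_{j-1}}\eps<s_{i,j}\leq\eps$, and $s_{i,j}$ is multiplied by at least $e^D$ when $i$ increases by $D$. So when $d_{j-1}>D$, at most $2d_{j-1}/D$ multiples of $D$ have $T_i=j$. Hence, for \emph{every} configuration, the number $N_1$ of good indices satisfies
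\begin{equation}\label{e:N1}
N_1\geq\frac J{4D}-\ln(1+|\pi|)-C .
\end{equation}

\medskip\noindent\emph{Step 2: majorants.}
Put $\zeta=\frac12(\delta e^{-D}\eps)^2$. For each good $i$ we shall choose $\eta_i,\mu_i\in I$, depending only on $\xi_{i+1},\dots,\xi_{T_i-1}$. We set
\[
\chi_i=\begin{cases}1-\zeta&\text{if $i$ is good, $\xi_i=\eta_i$ and $\xi_{T_i}=\mu_i$,}\\1&\text{otherwise,}\end{cases}
\qquad H_0=1,\quad H_i=\esp_i(\chi_iH_{i-1}).
\]
The choices are made by induction on $i$, so that
\begin{itemize}
\item[(a)] $|F_i|\leq H_i$;
\item[(b)] $|F_i(\xi)-F_i(\xi')|\leq8C_1s_{i,j}H_i(\xi)$ whenever $i<j\leq J$ and the configurations $\xi,\xi'$ agree at $i+1,\dots,j-1$.
\end{itemize}
Both hold for $i=0$. Assume them for $i-1$. For any choice of $\eta_i,\mu_i$, Lemma~\ref{l:chain} gives
\begin{align*}
|F_i(\xi)-F_i(\xi')|&\leq\esp_i\bigl((2C_1s_{i,j}+8C_1s_{i-1,j})H_{i-1}\bigr)(\xi)\\
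&\leq4C_1s_{i,j}\,\esp_iH_{i-1}(\xi)\leq8C_1s_{i,j}H_i(\xi).
\end{align*}
This is (b). Property (a) is clear unless $i$ is good and $\xi_{T_i}=\mu_i$.

\medskip\noindent\emph{Step 3: cancellation.}
Fix $\xi_{i+1},\dots,\xi_{j-1}$ such that $i$ is good and $T_i=j$. Write $s=s_{i,j}$ and $B=B_{l_{i,j}}$. By \eqref{e:good}, no $\chi_{i'}$ with $i'<i$ depends on $\xi_j,\dots,\xi_J$. So $H_{i-1}$ depends only on the value $\eta$ of $\xi_i$; call it $H^\eta$. Let $\eta_i$ minimize $H^\eta$. We need $\mu_i\in I$ such that
\begin{equation}\label{e:gain}
q|F_i|\leq\sum_\eta H^\eta-\zeta H^{\eta_i}\qquad\text{whenever }\xi_j=\mu_i .
\end{equation}

Suppose there is none. For each $\mu\in I$, choose $\xi_j=\mu$ and $\xi_{j+1},\dots,\xi_J$ violating the inequality. At this configuration let $V_\mu=F_i/|F_i|$, and let $Z_{\eta\mu}$ be the value of $U_iF_{i-1}/H^\eta$ for $\xi_i=\eta$. Then $|Z_{\eta\mu}|\leq1$ and
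\[
\sum_\eta H^\eta\bigl(1-\Re\langle Z_{\eta\mu},V_\mu\rangle\bigr)<\zeta H^{\eta_i}.
\]
The terms are nonnegative, so $|Z_{\eta\mu}-V_\mu|\leq\sqrt{2\zeta}\leq\delta s$ for all $\eta,\mu$.

By (b), $F_{i-1}/H^\eta$ varies by $O(s_{i-1,j})=O(\delta s)$ when $\mu$ varies. Put $X^\eta=X(h_i(\eta))$ and $Y^\mu=Y(h_j(\mu))$. Since $s\leq\delta$, Lemma~\ref{l:chain}(4) gives vectors $v_\eta$, of norm at most $1$ and independent of $\mu$, with
\[
V_\mu=v_\eta-B(X^\eta,Y^\mu)v_\eta+O(\delta s).
\]
Let $V$ be one of the unit vectors $V_\mu$. Then $v_\eta=V+O(s)$, hence
\[
V_\mu=v_\eta-B(X^\eta,Y^\mu)V+O(\delta s).
\]
Taking differences in both $\eta$ and $\mu$, we obtain
\[
B(X^\eta-X^{\eta'},Y^\mu-Y^{\mu'})V=O(\delta s).
\]
By admissibility and bilinearity, $B(X,Y)V=O(\delta s)$ whenever $|X|,|Y|\leq1$. For small $\delta$ this contradicts Lemma~\ref{l:hol}(1). So \eqref{e:gain} can be achieved, and (a) follows.

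\medskip\noindent\emph{Step 4: counting the gains.}
Let $N_2$ count the good $i$ with $\xi_i=\eta_i$, and let $N_3$ count those for which also $\xi_{T_i}=\mu_i$. Then $|F_J|\leq H_J=\esp(1-\zeta)^{N_3}$. For $0<x\leq1$, put $\phi(x)=1-(1-x)/q$.

Whether $i$ is good, and the value of $\eta_i$, are determined by the variables to the right of $i$. Exposing the variables from right to left therefore gives $\esp\bigl(x^{N_2}\phi(x)^{-N_1}\bigr)=1$.

For each $j$, at most one index $i$ counted by $N_2$ has $T_i=j$. Its existence, and the value of $\mu_i$, are determined by the variables to the left of $j$. Exposing from left to right gives $\esp\bigl(x^{N_3}\phi(x)^{-N_2}\bigr)=1$.

Take $x=(1-\zeta)^2$. By the Cauchy--Schwarz inequality,
\[
H_J^2\leq\esp\,\phi(x)^{N_2}\leq\phi(\phi(x))^{\min N_1}.
\]
As $\frac14\leq\phi(\phi(x))<1$, the proposition follows from \eqref{e:N1}.\qed

\section{Contracting chains in linear groups}\label{s:walk}

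\begin{miniabstract}
We show that a Zariski dense random walk is, conditionally and with high probability, a chain of linear length. This yields the uniform spectral gap.
\end{miniabstract}

Let $\rho$ be a probability measure on $\G$ with an exponential moment, such that $\Gamma_\rho$ is Zariski dense. Let $\pi$ be as before and let $\varrho$ be any Borel map from $\G$ to the unitary group of $\mathcal K$. We consider the functions $f:\G\to\mathcal H$ with $f(glu)=\pi(l)^{-1}f(g)$ for $l\in L$ and $u\in N$. They are determined by their restrictions to $K_\nc$. Put
\[
m_\gamma(f)=\sup_{k\in K,\ k\neq k'\in kK_\nc}\frac{|f(k)-f(k')|}{\|k-k'\|^\gamma},\qquad P_\pi f(x)=\int\varrho(g)f(gx)\,\di\rho(g).
\]

\begin{theorem}\label{t:gap}
For every small $\gamma>0$ and every $t_0>0$ there are $C,c>0$ such that, for all $\pi$ with $|\pi|\geq t_0$, all $\mathcal K$ and $\varrho$, and all $n\geq0$,
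\[
\|P_\pi^nf\|_\gamma\leq C(1+|\pi|)^2e^{-cn}\|f\|_\gamma .
\]
\end{theorem}

\subsection{Notations and preliminaries}

\subsubsection{A proximal representation}
Let $\mathbf e$ be a unit vector of the line $\wedge^{\dim\fr n}\fr n$ in $\wedge^{\dim\fr n}\fr g$, and let $W$ be the span of $\G\mathbf e$. The transpose of $g$ acts on $W$ as the adjoint of $g$. The line $\R\mathbf e$ is the highest weight space, so $W$ is irreducible under $\G^\circ$. The stabilizer of this line is $LN$. Hence the flag variety $\mathcal P=\G/LN=K/M$ embeds in $\prob(W)$, and $Y\mapsto Y\mathbf e$ is injective on $\bar{\fr n}$. By the Bruhat decomposition, $\Omega=\{g:\langle\mathbf e,g\mathbf e\rangle\neq0\}$.

The semigroup $T_\rho$ generated by the support of $\rho$ is Zariski dense in $\G$, so it is strongly irreducible on $W$. It is proximal on $W$ because its Zariski closure is, by the theorem of Goldsheid and Margulis \cite{GM89}. Thus (F2) and (F3) hold in $W$.

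If $g=kak'$ is a Cartan decomposition, then $\theta(a)\leq\|\wedge^2g\|_W/\|g\|_W^2$. Taking powers of a proximal element and a subsequence, we find elements
\begin{equation}\label{e:cartan}
k_ia^{(i)}k'_i\in T_\rho,\qquad\theta(a^{(i)})\to0,\qquad k_i\to k_\infty,\quad k_i'\to k'_\infty\quad\text{in }K^\circ .
\end{equation}

\begin{lemma}\label{l:B}
There are $m_0\geq1$, $c>0$ and a finite set $\mathcal B\subset(\operatorname{supp}\rho)^{m_0}\cap\G^\circ$ such that $\max_{b\in\mathcal B}|\langle v',bv\rangle|\geq c\|v\|\|v'\|$ for all $v,v'\in W$.
\end{lemma}

\begin{proof}
Let $E_m\subset\operatorname{End}(W)$ be the span of the products of $m$ elements of $\operatorname{supp}\rho$ that lie in $\G^\circ$. Choose $m_0$ such that $E=E_{m_0}$ has maximal dimension. If $g$ is such a product of length $m$, then $gE=E_{m+m_0}$. Hence $gg'E=g'gE$ for $g,g'\in T_\rho\cap\G^\circ$.

The Zariski closure of this semigroup has finite index in $\G$, so the identity holds for all $g,g'\in\G^\circ$. Since $\Ad\G^\circ$ is generated by commutators, $E$ is stable under $\G^\circ$. Thus $Ev=W$ for every $v\neq0$. Take $\mathcal B$ spanning $E$ and use compactness of the unit sphere.
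\end{proof}

\subsubsection{Regularity of the iterates}
For $k\in K$, write $gk\in(g\cdot k)e^{H(g,k)}N$ with $g\cdot k\in K$. This action of $\G$ on $K$ commutes with right translation by $M$.

Let $g'\in\G_\nc$ and $\eps=\|g\|^d\|g'-1\|$. Then $\|gg'g^{-1}-1\|\leq\eps$. So the $K$-components of $g$ and $gg'$ lie in the same coset of $K_\nc$, and for small $\eps$ their $K$- and $\fr a$-components differ by at most $C\eps$. Consequently
\begin{equation}\label{e:move}
|f(gg')-f(g)|\leq C(1+|\pi|)\|f\|_\gamma\bigl(\|g\|^d\|g'-1\|\bigr)^\gamma .
\end{equation}
Since $K_\nc$ is connected, we also get, for $k'\in kK_\nc$,
\begin{equation}\label{e:lip}
\|g\cdot k-g\cdot k'\|+|H(g,k)-H(g,k')|\leq C\|g\|^d\|k-k'\| .
\end{equation}

\begin{lemma}\label{l:LY}
For small $\gamma>0$ there are $C,c>0$ such that, for all $\pi$, $\varrho$ and $n$,
\[
m_\gamma(P_\pi^nf)\leq Ce^{-cn}m_\gamma(f)+C(1+|\pi|)\|f\|_\infty .
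\]
\end{lemma}

\begin{proof}
Let $k_2\in k_1K_\nc$. There is $m\in M\cap K_\nc$ with $\|k_1-k_2m\|\leq Cd(k_1M,k_2M)$, and then $\|m-1\|\leq C\|k_1-k_2\|$. By equivariance,
\[
|f(k_1)-f(k_2)|\leq Cm_\gamma(f)d(k_1M,k_2M)^\gamma+C(1+|\pi|)\|f\|_\infty\|k_1-k_2\|^\gamma .
\]
Apply this to $S_n\cdot k$ and $S_n\cdot k'$. With (F2) and \eqref{e:lip}, it gives the lemma with a second constant depending on $n$. Fix $n$ with $Ce^{-cn}\leq\frac12$ and iterate, using $\|P_\pi f\|_\infty\leq\|f\|_\infty$.
\end{proof}

\subsection{Aligned products}

In this subsection, norms are taken in $W$. Say that $w\in\G$ is \emph{$\eps_0$-aligned} if
\[
|\langle\mathbf e,k'_\infty b'\,w\,bk_\infty\mathbf e\rangle|\geq\eps_0\|w\|\qquad\text{for all }b,b'\in\mathcal B .
\]
Say that a vector $v\neq0$ is \emph{$\eps_0$-aligned} if $|\langle\mathbf e,k'_\infty b'v\rangle|\geq\eps_0\|v\|$ for all $b'\in\mathcal B$.

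\begin{lemma}\label{l:align}
There are $m_1\geq1$, $\eps_0>0$ and $R\geq1$ with the following properties.
\begin{enumerate}
\item Let $S,S'$ be independent with law $\rho^{*m_1}$. For all $w\in\G$ and $v\neq0$, each of $SwS'$ and $Sv$ is $\eps_0$-aligned with probability at least $15/16$.
\item Let $t_b,t'_b\in\G^\circ$ lie in small enough fixed neighbourhoods of $bk_\infty$ and $k'_\infty b$. If $w$ is $\eps_0$-aligned, the family $(t'_{b'}wt_b)_{(b',b)\in\mathcal B^2}$ is $R$-admissible. If the vector $w\mathbf e$ is $\eps_0$-aligned, then $t'_{b'}w\in\Omega$ and $|\bar u(t'_{b'}w)|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (F2), the law of $\R S_nv$ converges, uniformly in $v$, to a measure giving no mass to hyperplanes. So for any $p_0>0$ there are $m_1$ and then $\eps>0$ such that
\[
\prob\bigl(|\langle v',Sv\rangle|<\eps\|S\|\|v\|\|v'\|\bigr)\leq p_0\qquad\text{for all }v,v' .
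\]
There is a unit vector $v'$ with $\|wv\|\geq\|w\||\langle v',v\rangle|$ for all $v$. Apply the bound to $S'$, with this $v'$ and $v=bk_\infty\mathbf e$, and then apply it to $S$. Outside an event of probability $2|\mathcal B|^2p_0$, all the required coefficients of $SwS'$ are at least $c\eps^2\|S\|\|w\|\|S'\|$. For $Sv$ one application suffices.

(2) Let $h=t'_{b'}wt_b$. For small neighbourhoods, $|\langle\mathbf e,h\mathbf e\rangle|\geq c\|h\|$. So $hLN$ stays in a compact subset of the open cell of $\mathcal P$, and $\bar u(h)$ is bounded. The same argument proves the last assertion. By transposition $u(h)$ is bounded too. Thus $l=\ell(h)$ satisfies $\|l\|\leq C|\langle\mathbf e,l\mathbf e\rangle|$. Since $(\Ad(l)Y)\mathbf e=lY\mathbf e/\langle\mathbf e,l\mathbf e\rangle$, this bounds $\theta(l)$.

Let $\varphi$ be a linear form of norm $1$ on $\bar{\fr n}_1$, and let $r\in\R$. The vector $h\mathbf e/\langle\mathbf e,h\mathbf e\rangle=\bar u(h)\mathbf e$ equals $\mathbf e+Y(h)\mathbf e$ plus terms in other weight spaces. So there is $v'\in W$, with $\|v'\|\geq c$, such that
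\[
\varphi(Y(h))-r=\frac{\langle v',h\mathbf e\rangle}{\langle\mathbf e,h\mathbf e\rangle}\qquad\text{for all }h\in\Omega .
\]
Fix $b$ and put $v=wt_b\mathbf e$. The denominator is at most $C\|v\|$ in absolute value. By Lemma~\ref{l:B}, some $b'$ makes the numerator at least $c\|v\|$. Taking for $r$ one of the values of $\varphi(Y(h))$, we see that $\varphi\circ Y$ oscillates by at least $c$ on the family. By duality, this is the condition on the convex hull for $Y$. The condition for $X$ follows by transposition.
\end{proof}

\subsection{Extraction of a chain}

From now on $I=\mathcal B^2$, and $m_1,\eps_0,R$ are given by Lemma~\ref{l:align}.

\begin{proposition}\label{p:pivot}
For every $\delta\in(0,1)$ there are $D,C,c>0$ with the following property. Given $n$ and $x\in\G$, one can construct independent $g_1,\dots,g_n$ with law $\rho$, a $\sigma$-field $\mathcal F$, and an event in $\mathcal F$ of probability at least $1-Ce^{-cn}$ on which the following hold.
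\begin{enumerate}
\item There are an $(R,\delta,D)$-chain of length $J\geq cn$, an element $h_0\in\G$ with $\|h_0\|\leq Ce^{\delta J}$, and $l\in L$, all $\mathcal F$-measurable, such that
\[
g_1\cdots g_nx\in h_0\,a_0h_1(\xi_1)a_1\cdots h_J(\xi_J)a_J\,y\,l\,N .
\]
Given $\mathcal F$, the $\xi_j$ are independent and uniform in $I$.
\item Given $\mathcal F$, the word $(g_1,\dots,g_n)$ is made of consecutive pieces numbered $0,\dots,J+1$. The two extreme pieces are constant, and piece $j$ depends only on $\xi_j$ for $1\leq j\leq J$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: blocks.}
By \eqref{e:cartan}, choose $g_*=kak'\in T_\rho$ with $\theta(a)\leq\delta$ and $k,k'$ very close to $k_\infty,k'_\infty$. Write $g_*$ as a word in $\operatorname{supp}\rho$, and each $b\in\mathcal B$ as such a word of length $m_0$.

Sample independent words $\mathsf w_*$ and $\mathsf w_b,\mathsf w'_b$, for $b\in\mathcal B$, from product measures of $\rho$ conditioned on small neighbourhoods of these words. Choose independent uniform indices $b,b'\in\mathcal B$, and let $\mu$ be the law of the word $\mathsf w_b\mathsf w_*\mathsf w'_{b'}$. Its product is $t_b\,a\,t'_{b'}$, where, identifying words with their products,
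\[
t_b=\mathsf w_b\mathsf w_*(ak')^{-1},\qquad t'_{b'}=k'\mathsf w'_{b'} .
\]
For small neighbourhoods these are as in Lemma~\ref{l:align}(2). If $m_2$ is the length of the word, $\mu$ has bounded density with respect to $\rho^{\otimes m_2}$. So $\rho^{\otimes m_2}=p\mu+(1-p)\mu'$ for some $p\in(0,1)$ and some probability measure $\mu'$.

Cut $(g_1,\dots,g_n)$ into $n'$ \emph{blocks} of length $m_3=m_2+2m_1$. We condition on the remaining letters at the right end and absorb them in $x$. Each block is a \emph{core} of length $m_2$ between two \emph{buffers} of length $m_1$. Mark the blocks independently with probability $p$. Sample the marked cores as above, the other cores from $\mu'$, and the buffers from $\rho^{\otimes m_1}$.

\medskip\noindent\emph{Step 2: elimination.}
Initially, the marked blocks are the living ones. The \emph{gap} between two consecutive living blocks is the word strictly between their cores. It is bad if its product is not $\eps_0$-aligned. The \emph{terminal gap} is the word $w$ to the right of the last living core. It is bad if $wx\mathbf e$ is not $\eps_0$-aligned.

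As long as there is a bad gap, take the leftmost one and kill the two blocks that bound it, or the single block if it is terminal. Label a killed block by an opening bracket if it was on the left of this gap, and by a closing bracket otherwise. At the end, call \emph{run} a maximal interval of blocks containing no survivor.

We claim that for every set $\mathcal U$ of blocks,
\begin{equation}\label{e:peierls}
\prob(\mathcal U\text{ is a union of runs})\leq(1-p/2)^{|\mathcal U|}.
\end{equation}
The gaps that caused the deaths in $\mathcal U$ are nested or disjoint, and their bounding blocks are all distinct. They can be read from the labels by matching brackets, an unmatched opening bracket corresponding to a terminal gap.

Fix a possible labelling of $\mathcal U$ with $r$ marked blocks. It prescribes at least $r/2$ gaps, all of which must be bad. Condition on the marks and on the cores, and examine these gaps by increasing length. The two extreme buffers of a gap, or the first buffer of a terminal gap, belong to no gap examined earlier. By Lemma~\ref{l:align}(1), each gap is bad with conditional probability at most $1/16$. So the labelling has probability at most $(1-p)^{|\mathcal U|-r}p^r4^{-r}$. Summing over the three possible states of each block gives \eqref{e:peierls}.

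\medskip\noindent\emph{Step 3: long gaps.}
The number of unions of at most $n'/D_1$ intervals of blocks is at most $e^{\eps(D_1)n'}$, where $\eps(D_1)\to0$ as $D_1\to\infty$. So \eqref{e:peierls} gives the following: for every $\eps_1>0$ there is $D_1$ such that, with high probability, the runs of length at least $D_1$ cover at most $\eps_1n'$ blocks. Taking $\eps_1=\frac12$, we see that the number $J+1$ of survivors satisfies $J\geq c_1n$ with high probability, for some $c_1>0$.

Let $w_1,\dots,w_J$ be the gaps between survivors, and let $w_0$ be the word before the first surviving core. Put $r_i=1+\ln\|g_i\|$ and $d_j=C_2\sum_{g_i\text{ in }w_j}r_i$. If $h=t'_{b'}w_jt_b$ with $j\geq1$, then $\|\ell(h)\|\leq C\|w_j\|$. Moreover $z_\alpha(l)\geq\|l\|^{-d}$ on $L_0$. So if $C_2$ is large in terms of $a$, the lower bounds involving $d_j$ in the definition of a chain hold. They are not affected by the multiplications by elements of $M$ in Step 4.

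Let $\eps_2=c_1\min(\delta,\frac18)/C_2$. By the exponential moment and a union bound, there is $\eps_1>0$ such that, with high probability, $\sum_ir_i\leq Cn$ and every set of at most $3\eps_1n$ indices has $\sum r_i\leq\eps_2n$. Take $D_1$ corresponding to this $\eps_1$.

A word $w_j$ with $d_j>D$ is of one of two kinds. It may contain a run of length at least $D_1$; such words have at most $2\eps_1n$ letters in total. Otherwise it has at most $m_3(D_1+1)$ letters, one of which satisfies $r_i>D/(C_2m_3(D_1+1))$. For large $D$, such words have at most $\eps_1n$ letters in total. Hence, with high probability,
\[
\sum_{0\leq j\leq J,\ d_j>D}d_j\leq\min(\delta,\tfrac18)J .
\]
In particular $\ln\|w_0\|\leq D+\delta J$. We also take $D$ so large that $z_\alpha(a)\geq e^{-D}$ for all $\alpha$.

\medskip\noindent\emph{Step 4: the chain.}
The elimination reads a marked core only after its block has been killed. So changing the indices $b,b'$ of the survivors does not change its course. Let $\mathcal F$ be generated by the set of survivors and by all the sampled data, except the indices $b'$ on the left and $b$ on the right of $w_1,\dots,w_J$. Given $\mathcal F$, these pairs $\xi_j=(b',b)$ are independent and uniform, and (2) holds. We have
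\[
g_1\cdots g_nx=h_0\,a\,\tilde h_1\,a\cdots\tilde h_J\,a\,\tilde h_{J+1},
\]
where $h_0$ and $\tilde h_{J+1}$ are $\mathcal F$-measurable and $\|h_0\|\leq C\|w_0\|$. By Lemma~\ref{l:align}(2), each $\tilde h_j=t'_{b'}w_jt_b$ is an $R$-admissible family, contained in one component of $\G$, and $|\bar u(\tilde h_{J+1})|\leq R$.

Choose $\mathsf m_0=1$ and $\mathsf m_1,\dots,\mathsf m_J\in M$ such that $h_j=\mathsf m_{j-1}\tilde h_j\mathsf m_j^{-1}$ lies in $\G^\circ$. These families are still $R$-admissible. Take $a_j=\mathsf m_ja\mathsf m_j^{-1}$, $y=\bar u(\mathsf m_J\tilde h_{J+1})$ and $l=\ell(\mathsf m_J\tilde h_{J+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Choose $\delta\leq1/(4d)$ as in Proposition~\ref{p:dolg}, and apply Proposition~\ref{p:pivot} to
\[
P_\pi^nf(x)=\esp\bigl(\varrho(g_n)\cdots\varrho(g_1)f(g_1\cdots g_nx)\bigr).
\]
Let $\varrho_j$ be the product of the $\varrho(g_i)$ over piece $j$. On the event of that proposition, the conditional expectation given $\mathcal F$ has the same norm as $\esp\bigl(U_J\cdots U_1\varrho_0f(h_0x_0)\mid\mathcal F\bigr)$.

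Let $x_0'=\bar u(w_{0,J_0+1})$, which depends only on $\xi_1,\dots,\xi_{J_0}$. By Lemma~\ref{l:chain} and \eqref{e:move},
\[
|f(h_0x_0)-f(h_0x_0')|\leq C(1+|\pi|)\bigl(e^{d\delta J}e^{-J_0}\bigr)^\gamma\|f\|_\gamma .
\]
After replacing $x_0$ by $x_0'$, Proposition~\ref{p:dolg} applies in each joint eigenspace. Therefore
\[
\|P_\pi^nf\|_\infty\leq C(1+|\pi|)e^{-cn}\|f\|_\gamma .
\]
Lemma~\ref{l:LY}, applied to $f$ and then to $P_\pi^nf$, completes the proof.
\end{proof}

\section{The renewal theorem}\label{s:renewal}

\begin{miniabstract}
We prove Theorem~\ref{t:general}. We continue the resolvent to a strip, treat regular functions by moving a contour, and pass to H\"older functions by smoothing.
\end{miniabstract}

\subsection{Preliminaries}\label{ss:renprel}

Let $\rho$ be as in Theorem~\ref{t:general}, and let $\G$ be the Zariski closure of $\Gamma_\rho$. Since $\fr g$ acts irreducibly on $\R^d$, there is a unique highest restricted weight $\chi\neq0$, and $M$ fixes it. Let $V^+$ be its weight space and put $\sigma(g,k)=\chi(H(g,k))$. Then
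\begin{equation}\label{e:cone}
gkv=e^{\sigma(g,k)}(g\cdot k)v\qquad(g\in\G,\ k\in K,\ v\in V^+).
\end{equation}
The other weights are obtained from $\chi$ by subtracting positive roots. So, for a Cartan decomposition $g=kak'$,
\begin{equation}\label{e:near}
\operatorname{dist}(gx,KV^+)\leq\theta(a)\|g\|\|x\| .
\end{equation}

If $f$ is supported in a fixed compact subset of $(\R^d\setminus\{0\})\times\Abf$, then
\begin{equation}\label{e:green}
|P^nf(x,a)|\leq Ce^{-cn}\|x\|^{-\eta}\|f\|_\infty,\qquad G|f|(x,a)\leq C\min(1,\|x\|^{-\eta})\|f\|_\infty .
\end{equation}
The first bound comes from (F1). The second follows by summing and by the Markov property at the first visit to the support.

\subsection{Non-unitary perturbations}

In this subsection $\gamma$ is a fixed small number. For functions on $K\times\Abf$, put
\[
P(z)f(k,a)=\int e^{-z\sigma(g,k)}f(g\cdot k,ga)\,\di\rho(g).
\]
Let $\tau$ be an irreducible unitary representation of $M$, and let $|\tau|$ be the norm of $\di\tau$. Let $\mathcal C^\gamma_\tau$ be the space of maps $f:K\to\mathcal H_\tau\otimes\C^\Abf$ with $f(km)=\tau(m)^{-1}f(k)$ and $\|f\|_\gamma<\infty$. On this space $P(it)=P_\pi$, where $\pi(me^H)=e^{it\chi(H)}\tau(m)$ and $\varrho$ permutes the coordinates of $\C^\Abf$.

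Put $M'=M\cap K_\nc$, and call $\tau$ \emph{flat} if it is trivial on the identity component $M'^\circ$. We always have $c|t|\leq|\pi|\leq C(|\tau|+|t|)$. If $\tau$ is not flat, then $|\pi|\geq c$, since $M'^\circ$ is compact and connected. So Theorem~\ref{t:gap} covers everything except flat $\tau$ with small $t$.

By Lemma~\ref{l:LY} and Hennion's theorem \cite{Hen93}, $P=P(0)$ has essential spectral radius less than $1$ on each $\mathcal C^\gamma_\tau$. Thus $1-P$ is Fredholm of index zero. The next lemma is the only place where (SG) is used.

\begin{lemma}\label{l:flat}
For all but finitely many flat $\tau$, the operator $1-P$ is invertible on $\mathcal C^\gamma_\tau$, and the inverses are uniformly bounded.
\end{lemma}

\begin{proof}
Otherwise there are distinct flat $\tau_i$ and $f_i\in\mathcal C^\gamma_{\tau_i}$ with $\|f_i\|_\gamma=1$ and $\|f_i-Pf_i\|_\gamma\to0$. By Lemma~\ref{l:LY}, $\|f_i\|_\infty$ is bounded below. We rescale so that $\|f_i\|_\infty=1$ and drop the index $i$. Only finitely many $\tau$ are trivial on $M^\circ=M'^\circ\mathbf C$. As $\mathbf C$ is normal, we may therefore assume that $\tau(\mathbf C)$ fixes no nonzero vector.

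Let $\nu$ be the stationary measure on $\mathcal P$. Its $M$-invariant lift $\tilde\nu$ to $K$ is stationary. The function $|f|$ on $\mathcal P$ has bounded H\"older norm, and $|f|\leq P^n|f|+o(1)$ for each $n$. By (F2), $\int|f|\di\nu\to1$. Stationarity also gives
\begin{equation}\label{e:almost}
\iint|\varrho(g)f(g\cdot k)-f(k)|^2\,\di\rho\,\di\tilde\nu=2\Re\int\langle f-Pf,f\rangle\,\di\tilde\nu\longrightarrow0 .
\end{equation}

Fix a small $r>0$. The Gaussian kernel is positive definite, so there is a map $\Phi$ from the unit ball of $\mathcal H_\tau$ to a real Hilbert space with
\[
\langle\Phi(v),\Phi(v')\rangle=|v||v'|e^{-|v-v'|^2/r^2}.
\]
Its Lipschitz constant is at most $1+2/r$, in any dimension. Put
\[
T(k)=\sum_{m\in M'/M'^\circ}\ \sum_{a\in\Abf}\Phi(f(km,a)).
\]
The number $n_0$ of terms is fixed, and $|T|\geq|f|$. The function $T$ is defined on $K/M'=\mathcal P\times Q$, where $\tilde\nu$ becomes the product of $\nu$ and Haar measure. It is uniformly H\"older in the first variable, and $\|T-PT\|_2\to0$ by \eqref{e:almost}.

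By (F2), $P^nT$ is within $Ce^{-cn}$ of a function on $Q$. So $T$ is $o(1)$-close in $\mathrm L^2$ to a function on $Q$, which is again almost invariant. By (SG), applied to each coordinate, $T$ is $o(1)$-close to a locally constant function on $Q$. Hence
\begin{equation}\label{e:corr}
\liminf\int_K\int_{\mathbf C}\langle T(k),T(ku)\rangle\,\di u\,\di\tilde\nu(k)\geq1 .
\end{equation}

On the other hand, let $0<|v'|\leq1$. The orbit $\tau(\mathbf C)v'$ is connected and has barycentre $0$. So it contains at least $|v'|/(5\sqrt r)$ points at mutual distances at least $5\sqrt r$. Balls of radius $2\sqrt r$ centred on the orbit all have the same mass for the invariant measure. Hence every ball of radius $\sqrt r$ has mass at most $5\sqrt r/|v'|$. It follows that
\[
\int_{\mathbf C}\langle\Phi(v),\Phi(\tau(u)^{-1}v')\rangle\,\di u\leq5\sqrt r+e^{-1/r}\qquad(|v|,|v'|\leq1).
\]
Since $\mathbf C$ commutes with $M'$, the integral in \eqref{e:corr} is at most $n_0^2(5\sqrt r+e^{-1/r})$. This is a contradiction for small $r$.
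\end{proof}

\begin{proposition}\label{p:strip}
There are $\beta,C>0$ such that, for every $\tau$, the family $z\sum_nP(z)^n$ extends holomorphically from $0<\Re z<2\beta$ to $|\Re z|<2\beta$, as a family of operators from $\mathcal C^\gamma_\tau$ to continuous functions. Its norm is at most $C(1+|\tau|+|z|)^3$.
\end{proposition}

\begin{proof}
By (F1) and \eqref{e:cone}, $\|P(z)^nf\|_\infty\leq Ce^{-cn\Re z}\|f\|_\infty$ for $0\leq\Re z\leq\eta$. By \eqref{e:lip}, $P(z)$ is holomorphic and bounded on $\mathcal C^\gamma_\tau$ near $z=0$, uniformly in $\tau$.

For small $s>0$, the Fredholm operator $1-P(s)$ is injective, hence invertible, and $\|(1-P(s))^{-1}f\|_\infty\leq C\|f\|_\infty/s$. By the analytic Fredholm theorem, $(1-P(z))^{-1}$ is meromorphic near $0$, and this bound shows that the pole at $0$ is at most simple. Use this for the finitely many exceptions in Lemma~\ref{l:flat}, and a Neumann series for the other flat $\tau$. We obtain a small $r>0$ such that $z(1-P(z))^{-1}$ is holomorphic and uniformly bounded on $|z|<r$, for all flat $\tau$.

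Now suppose that $\tau$ is not flat or that $|t|\geq r/2$. Let $\|f\|_\gamma\leq1$. On the disc $|z-it|\leq r/4$ we have $\|P(z)^nf\|_\infty\leq e^{Cn}$. On its vertical diameter, Theorem~\ref{t:gap} gives the bound $C(1+|\tau|+|t|)^2e^{-cn}$. Seen from $s+it$, the harmonic measure of the diameter in the relevant half-disc tends to $1$ as $s\to0$. By the two-constants theorem there is $\beta>0$ such that
\[
\|P(s+it)^nf\|_\infty\leq C(1+|\tau|+|t|)^2e^{-cn/2}\qquad(|s|<2\beta).
\]
So the series itself converges there. For $\beta\leq r/4$ the two regions cover the strip, and the continuations agree because they agree for $\Re z>0$.
\end{proof}

\subsection{Regular functions}

Here $f$ is supported in a fixed compact subset of $(\R^d\setminus\{0\})\times\Abf$ and $\|f\|_{\mathcal C^m}\leq1$, where $m$ is a large fixed integer. The exponent $\beta\in(0,1]$ may decrease from line to line. Put $f'(x,a)=\partial_tf(e^tx,a)|_{t=0}$, so that $\partial_t[Gf(e^tx,a)]=Gf'(e^tx,a)$.

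\begin{lemma}\label{l:deriv}
There are $C,\beta>0$ such that $|Gf'(x,a)|\leq C\|x\|^\beta$ for all $(x,a)$.
\end{lemma}

\begin{proof}
First let $x=e^tkv$, with $k\in K$ and $v$ a unit vector of $V^+$. Put $\varphi_z(k,a)=\int_\R e^{zs}f(e^skv,a)\,\di s$. By \eqref{e:cone} and Fourier inversion,
\[
Gf'(e^tkv,a)=-\frac1{2\pi i}\int_{\Re z=\beta}e^{-zt}\,z\sum_nP(z)^n\varphi_z(k,a)\,\di z .
\]
By the Peter--Weyl theorem,
\[
\varphi_z=\sum_\tau\dim\tau\,\operatorname{tr}\varphi_{z,\tau},\qquad\varphi_{z,\tau}(k,a)=\int_M\varphi_z(ku,a)\tau(u)\,\di u .
\]
The columns of $\varphi_{z,\tau}$ belong to $\mathcal C^\gamma_\tau$. By integration by parts, their norms in the strip decay faster than any prescribed power of $1+|\tau|+|z|$, once $m$ is large. Both $\dim\tau$ and the number of $\tau'$ with $|\tau'|\leq|\tau|$ grow polynomially in $|\tau|$. So Proposition~\ref{p:strip} lets us move the contour to $\Re z=-\beta$ in each term and sum. This gives the bound $Ce^{\beta t}$.

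Now let $x$ be arbitrary, with $\|x\|=e^{-T}$. By \eqref{e:green} we may assume that $T$ is large. We omit the coordinate in $\Abf$, which is the same for the two walks below. Put $X_n=S_nx$, $n_1=\lfloor T/(2\lambda)\rfloor$ and $n_2=\lceil2T/\lambda\rceil$. Let $x'$ be a measurably chosen point of $KV^+$ nearest to $X_{n_1}$, and let $X_n'=g_n\cdots g_{n_1+1}x'$ for $n\geq n_1$.

We use (F1), (F3) in $W$ and \eqref{e:near}, together with the exponential moment for short products. They give $c_1>0$ such that, for every $\eps>0$, outside an event of probability $Ce^{-cT}$ depending on $g_1,\dots,g_{n_2}$,
\begin{gather*}
\bigl|\ln\|X_n\|+T-n\lambda\bigr|\leq\eps T\quad(n\leq n_2),\qquad\|X_{n_1}-x'\|\leq e^{-c_1T}\|X_{n_1}\|,\\
\|g_n\cdots g_{n_1+1}\|\leq e^{(n-n_1)\lambda+\eps T}\quad(n_1\leq n\leq n_2).
\end{gather*}
Take $\eps$ small. Then $f'(X_n)=0$ for $n<n_1$. For $n_1\leq n\leq n_2$ we have $\|X_n-X'_n\|\leq e^{-c_1T/2}\|X_n\|$, hence $|f'(X_n)-f'(X'_n)|\leq Ce^{-c_1T/2}$. Both $X_{n_2}$ and $X'_{n_2}$ have norm at least $e^{T/2}$, so later times contribute at most $Ce^{-\eta T/2}$ by \eqref{e:green}. The exceptional event contributes at most $C(n_2+1)e^{-cT}$. Thus
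\[
|Gf'(x)-\esp\,Gf'(x')|\leq Ce^{-cT}.
\]
Outside the exceptional event $\|x'\|\leq e^{-T/4}$, and the first case concludes.
\end{proof}

The statement of this lemma does not depend on the Euclidean norm. We now return to the norm of the introduction, and assume that $f$ is supported in $\{e^{-2}\leq\|x\|\leq e^2\}\times\Abf$.

\begin{lemma}\label{l:smooth}
The measures $\nu_{x,a}$ exist. There are $C,\beta>0$ such that $\Rc f$, extended by $0$ at the origin, lies in $\mathcal C^\beta_\omega$ and $\|\Rc f\|_{\beta,\omega}\leq C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:deriv}, for a unit vector $x$ the function $Gf(e^tx,a)$ has a limit as $t\to-\infty$, with error at most $Ce^{\beta t}$. This is also the limit, as $T\to\infty$, of
\[
\frac1T\int_{-T}^0Gf(e^tx,a)\,\di t=\frac1T\sum_n\esp\int_{-T}^0f(e^tS_nx,S_na)\,\di t .
\]
Put $\bar f(y,b)=\int_0^\infty f(ry,b)\frac{\di r}r$. The inner integral is bounded. It equals $\bar f(S_nx,S_na)$ if $2\leq\ln\|S_nx\|\leq T-2$, and it vanishes if $\ln\|S_nx\|\geq T+2$. By (F1), the right side is $\frac1T\sum_{n<T/\lambda}\esp\bar f(S_nx,S_na)+o(1)$.

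Every $\mathcal C^m$ function on $\Sb^{d-1}\times\Abf$ is of the form $\bar f$, with $f$ of comparable norm. So $\nu_{x,a}$ exists and the limit is $\nu_{x,a}(\bar f)/\lambda$. Together with \eqref{e:green}, this gives
\begin{equation}\label{e:decay}
|\Rc f(x,a)|\leq C\min(\|x\|,\|x\|^{-1})^\beta .
\end{equation}

Let $0<r\leq1$ and $\|x\|,\|y\|\geq r$. Use the exponential moment for the first $n$ terms of $G$ and \eqref{e:green} for the others. For small $\eta$, this bounds $|Gf(x,a)-Gf(y,a)|$ by $Ce^{Cn}\|x-y\|^\eta+Cr^{-1}e^{-cn}$. Optimizing in $n$,
\begin{equation}\label{e:local}
|Gf(x,a)-Gf(y,a)|\leq Cr^{-1}\|x-y\|^\beta .
\end{equation}
For unit vectors $x,y$, apply \eqref{e:decay} and \eqref{e:local} to $rx$ and $ry$, with $r\leq e^{-2}$. We get
\[
|\nu_{x,a}(\bar f)-\nu_{y,a}(\bar f)|\leq Cr^\beta+Cr^{-1}\|x-y\|^\beta .
\]
So $x\mapsto\nu_{x,a}$ is H\"older from the sphere to the dual of $\mathcal C^m$. Hence \eqref{e:local} holds for $\Pi_0f$, and for $\Rc f$, with a smaller $\beta$.

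Finally let $x\neq y$ and $r=\omega(x,y)^{\beta/4}$. If both norms lie in $[r,1/r]$, then $\|x-y\|\leq4r^{-2}\omega(x,y)$, and \eqref{e:local} gives $|\Rc f(x,a)-\Rc f(y,a)|\leq Cr$. Otherwise, since $\omega$ is comparable to the chordal distance, both points are within chordal distance $Cr$ of $0$ or of $\infty$. Then \eqref{e:decay} gives the bound $Cr^\beta$.
\end{proof}

\subsection{H\"older-continuous functions}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $\gamma\in(0,1]$, $\|f\|_{\gamma,\omega}\leq1$ and $f(0,\cdot)=0$. Choose a smooth $\psi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\psi(t-j)=1$, and put $f_j(y,a)=f(e^jy,a)\psi(\ln\|y\|)$. The usual $\gamma$-H\"older norm of $f_j$ is at most $Ce^{-\gamma|j|}$. Since $\Rc$ commutes with dilations,
\[
\Rc f(x,a)=\sum_j\Rc f_j(e^{-j}x,a).
\]

Mollify $f_j$ at a scale $h\leq1/10$. Apply Lemma~\ref{l:smooth} to the mollified function, and \eqref{e:green} and the definition of $\Pi_0$ to the difference. This gives
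\[
|\Rc f_j(x,a)-\Rc f_j(y,a)|\leq Ce^{-\gamma|j|}\bigl(h^\gamma+h^{-m}\omega(x,y)^\beta\bigr).
\]
Let $\kappa=\beta/(m+1)\leq\frac12$ and $h=\omega(x,y)^\kappa/10$. The right side is then at most $Ce^{-\gamma|j|}\omega(x,y)^{\kappa\gamma}$. As $\omega(e^{-j}x,e^{-j}y)\leq e^{|j|}\omega(x,y)$, the series converges in $\mathcal C^{\kappa\gamma}_\omega$ and
\[
\|\Rc f\|_{\kappa\gamma,\omega}\leq C\sum_je^{-(1-\kappa)\gamma|j|}<\infty .\qedhere
\]
\end{proof}

\appendix
\section{On the hypotheses and the exponent}

\begin{miniabstract}
We prove the three parts of Proposition~\ref{p:sharp}. For radial $f$, the term $\Pi_0f$ does not involve the measures $\nu_x$.
\end{miniabstract}

\begin{proof}[Proof of (1)]
Let $u=Gf$, and let $u_0>0$ be its limit at the origin. Choose $r$ such that $u(y)\leq u_0/2$ for $\|y\|\geq r$. For $\|y\|\leq r$ we have $|u(y)-u_0|\leq C\|y\|^\beta$. Fix a unit vector $x_0$ and put $Z=\max(0,\ln\|g_1x_0\|)$. For $T>0$ and $x=re^{-T}x_0$, the equation $u-Pu=f$ gives $\esp(u_0-u(g_1x))\leq Ce^{-\beta T}$. Hence
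\[
\prob(Z\geq T)\leq Ce^{-\beta T}+C\,\esp\bigl(e^{\beta(Z-T)}\mathbf 1_{Z<T}\bigr).
\]
Integrate over $T>0$ against $w(T)=e^{\eps\min(T,T_0)}$, where $0<\eps\leq\beta/2$. We have $\int_0^Zw\geq(w(Z)-1)/\eps$, and $w(T)\leq w(Z)e^{\eps(T-Z)}$ for $T\geq Z$. So
\[
\esp\,w(Z)-1\leq C\eps\bigl(1+\esp\,w(Z)\bigr),
\]
with $C$ independent of $\eps$ and $T_0$. Take $C\eps\leq\frac12$ and let $T_0\to\infty$. Then $\esp\|g_1x_0\|^\eps<\infty$. It remains to let $x_0$ run over a basis.
\end{proof}

\begin{proof}[Proof of (2)]
Identify $\R^4$ with $\C^2$, and fix $\vartheta$ with $\vartheta/\pi$ irrational. Let $\rho$ be the law of $e^{\pm i\vartheta}g'$, where the sign is uniform and $g'$ is independent and uniform on
\[
\left\{\begin{pmatrix}2&1\\1&1\end{pmatrix},\begin{pmatrix}1&1\\1&2\end{pmatrix}\right\}.
\]
The Zariski closure contains the connected irreducible group $\mathrm U(1)\cdot\SL_2(\R)$. So $\rho$ is strongly irreducible and $\Gamma_\rho$ is unbounded.

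Let $\psi\geq0$ be smooth, compactly supported and equal to $1$ on $[-1,1]$. For an integer $q\geq1$ with $\cos q\vartheta>0$, put
\[
f(y)=\psi(\ln\|y\|)\Bigl(\frac{y_1+y_2}{\|y\|}\Bigr)^q .
\]
Let $x=(e^{-T},0)$ with $T\geq1$, and let $X'_n=g'_n\cdots g'_1x$. Then $P^nf(x)=(\cos q\vartheta)^n\esp f(X'_n)$. The same identity for the radial integrals of $f$ shows that $\Pi_0f(x)=0$.

The vectors $X'_n$ have nonnegative entries, so $f(X'_n)\geq\psi(\ln\|X_n'\|)$. At each step their norm is multiplied by a factor in $[\sqrt2,3]$. So $f(X_n')\geq1$ for some $n\leq3T$, and
\[
\Rc f(x)\geq(\cos q\vartheta)^{3T}=\|x\|^{3|\ln\cos q\vartheta|}.
\]
The exponent is arbitrarily small for suitable $q$.
\end{proof}

\begin{proof}[Proof of (3)]
For $0<r\leq1$, let $f_r(y)=r^\gamma\max\bigl(0,1-|\ln(\|y\|/r)|/\lambda\bigr)$. The norms $\|f_r\|_{\gamma,\omega}$ are bounded. If $\|x\|=r$, then $Gf_r(x)\geq f_r(x)=r^\gamma$ and $\Pi_0f_r(x)=\lambda r^\gamma/2$. Thus $\Rc f_r(x)\geq\|x\|^\gamma/2$. Letting $r\to0$ excludes every exponent larger than $\gamma$.
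\end{proof}

\end{document}
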